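\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dirac}{\boldsymbol{\delta}}
\DeclareMathOperator{\Riem}{Riem}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dv}{div}

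\title[Logarithmic tails of gravitational waves]{Logarithmic tails of gravitational waves from dispersing matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an all-order classical soft graviton theorem for the nonlinear Einstein equations coupled to massive collisionless matter. For small hyperboloidal data that are smooth at the conformal boundary, null infinity is smooth and the waveform has a complete expansion in the terms $u^{-n}(\log u)^j$, $j\le n-1$. We compute the coefficient of $u^{-n}(\log u)^{n-1}$ for every $n$, in all angular harmonics. It depends only on the final momenta of the particles, and is given by a two-term recursion driven by the second-order post-Minkowskian waveform.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the late-time asymptotics of the gravitational radiation emitted by a dispersing cloud of massive particles. We work with the full Einstein--Vlasov system, for small data and without symmetry. Since gravity has long range, the particles drift logarithmically away from straight lines, and so do light rays. The result is a tower of terms $u^{-n}(\log u)^{n-1}$ in the waveform, where $u$ is retarded time. The \emph{all-order classical soft graviton theorem} is the prediction that their coefficients are fixed by the asymptotic momenta, whatever happened at finite times. We prove this in our setting, and we compute the coefficients.

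For $n=1,2$ the coefficients were found by Laddha, Saha, Sahoo and Sen \cite{LS,SS,SSS,Sahoo,SS2}; see also \cite{BC2,CFLN}. A formula for all $n$ was conjectured by Alessio, Di Vecchia and Heissenberg \cite{ADH}. Karan, Khatun, Mahajan, Sahoo and Sen \cite{KKMSS} derived the tower in the Newtonian limit, found that it differs from \cite{ADH} for generic multiparticle states, and proposed another relativistic formula. This was checked at the next order in velocity in \cite{KK}. The two conjectures agree in the spherical harmonics $\ell\ge n$. Fontaine \cite{Fontaine} recently reproduced that common part by isolating one interaction in the post-Minkowskian iteration, with an assumed form of the trajectories, and noted that a systematic derivation from the nonlinear Einstein equations was still missing. All of these works proceed by formal expansion.

To state the result, let $\HH$ be the future unit hyperboloid in Minkowski space, and let $\mu$ be a smooth compactly supported measure on $\HH$. Set $P=\int q\,d\mu(q)$ and
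\begin{equation}\label{eq:c}
c(p)=\int\frac{p+\gamma(2\gamma^2-3)q}{(\gamma^2-1)^{3/2}}\,d\mu(q)-2P,\qquad \gamma=-p\cdot q .
\end{equation}
Let $r_q(x)=(x\cdot x+(q\cdot x)^2)^{1/2}$. The linearized field of particles moving on the lines $\lambda\mapsto\lambda q+\nu c(q)$ is
\begin{equation}\label{eq:h}
h=\int(4q\otimes q+2\eta)\,e^{-\nu c(q)\cdot\pa}\,r_q^{-1}\,d\mu(q)=\sum_{j\ge0}\nu^jh^{(j)} .
\end{equation}
This is a formal power series in $\nu$, and $h^{(j)}$ is smooth on $\mathbb R^4\setminus0$ and homogeneous of degree $-1-j$. The field changes the velocities of the particles by
\begin{equation}\label{eq:z}
\dot z(p,\lambda)=\int_\lambda^\infty\Gamma[h]\big(\lambda'p+\nu c(p)\big)(p,p)\,d\lambda',
\end{equation}
where $\Gamma[h]$ denotes the linearized Christoffel symbols. Expand the Einstein tensor density $\cE(g)^{\alpha\beta}=|g|^{1/2}G^{\alpha\beta}$ as
\[
\cE(\eta+h)=\cE_1h+\cE_2(h,h)+\cE_3(h,h,h)+\cdots .
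\]
Given a null direction $k=(1,\mathbf k)$ and a complex null spatial polarization $\ve\perp k$, we define $B_n=B_n(k,\ve)$ by
\begin{multline}\label{eq:B}
\sum_{n\ge1}B_n\frac{\nu^{n-1}}{u^n}
=4\int\Big(\frac{(\ve\cdot p)^2\,k\cdot\dot z}{(k\cdot p)^2}-\frac{2(\ve\cdot p)(\ve\cdot\dot z)}{k\cdot p}\Big)d\mu(p)\\
-\frac1{2\pi}\int\dirac(u+k\cdot x)\,\cE_2(h,h)(\ve,\ve)\,d^4x,\qquad u>0,
\end{multline}
with $\dot z$ evaluated at $\lambda=-(u+\nu k\cdot c(p))/k\cdot p$. The integrals converge absolutely at each order in $\nu$. Thus \eqref{eq:B} is the lowest-order bremsstrahlung (cf.\ \cite{KT}) of particles on the displaced straight lines.

The hypothesis on the data in the following theorem is Definition~\ref{def:data}. The waveform $C$, which is the coefficient of $r^{-1}$ in the strain minus its final value, is defined in Section~\ref{sec:radfield}.

\begin{theorem}\label{mainthm}
Consider admissible hyperboloidal data for the massive Einstein--Vlasov system, with distribution function supported in a compact set $K$. If their size is small enough, depending on $K$, then the development has a smooth null infinity, complete to the future. Every particle has a final momentum, and the distribution $\mu$ of these momenta is smooth and compactly supported. As $u\to\infty$ the waveform has an expansion
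\begin{equation}\label{eq:expansion}
C(u,k,\ve)\sim\sum_{n\ge1}\sum_{j\le n-1}C_{n,j}(k,\ve)\,u^{-n}(\log u)^j,
\end{equation}
which may be differentiated termwise. The leading coefficients $C_n=C_{n,n-1}$ are
\begin{align}
C_1&=-4\int\Big(\frac{(\ve\cdot p)^2\,k\cdot c(p)}{k\cdot p}-(\ve\cdot p)\,\ve\cdot c(p)\Big)d\mu(p),\label{eq:C1}\\
C_n&=B_n+2(P\cdot k)\,C_{n-1},\qquad n\ge2.\label{eq:recursion}
\end{align}
\end{theorem}

In particular $C_n$ is a homogeneous polynomial of degree $n+1$ in $\mu$. It does not depend on the positions of the particles, on the total mass of the spacetime, or on the momentum carried away by radiation. There is no slow-motion assumption, since $K$ is arbitrary, and \eqref{eq:recursion} includes the harmonics $\ell<n$ on which the conjectures differ. In Appendix~\ref{app:explicit} we recover the known formulas for $n=2$ and for $\ell\ge n$. We have not compared \eqref{eq:recursion} term by term with the generating functions of \cite{KKMSS}.

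The theorem applies to small Cauchy data that are Schwarzschild outside a compact set (Appendix~\ref{app:schw}). In the language of scattering it describes the break-up of a single object. We do not treat bodies arriving from the infinite past, or compact bodies in the final state.

Global existence for small data is due to Lindblad--Taylor \cite{LT} and Fajman--Joudioux--Smulevici \cite{FJS}. We need smoothness at null infinity uniformly in time, so we give a separate proof in the spirit of Friedrich's vacuum theorem \cite{Fr86}; see \cite{JTV} for massless matter. Complete expansions were obtained in \cite{BVW} for linear waves on long-range spacetimes, in \cite{HV} for the vacuum equations, and in \cite{BVR} for the Vlasov--Poisson system.

\subsection{Notation}

The metric $\eta$ has signature $(-,+,+,+)$, and Newton's constant is $1$. We write $x=(t,\mathbf x)$, $r=|\mathbf x|$ and $u=t-r$. The Einstein--Vlasov system is $G=8\pi T$, $T=\int p\otimes p\,f\,dp$, where $f\ge0$ is a function on the future unit mass shell that is invariant under the geodesic flow.

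For a symmetric tensor $b$, we write $\bar b$ for its trace reversal, and $\Riem b$, $\Ric b$ for its linearized curvatures, with $(\Riem b)_{0i0j}=-\frac12\pa_t^2b_{ij}+\cdots$. Then $\cE_1b=-\frac12\Box\bar b$ if $\dv\bar b=0$, and always
\begin{equation}\label{eq:boxriem}
\Box\Riem b=-2\Riem(\Ric b).
\end{equation}
For $q\in\HH$, let $\dirac_q$ be the proper time measure on the line $\mathbb Rq$, and let $u_q=-q\cdot x-r_q$. Then
\begin{equation}\label{eq:LW}
\Box\big(F(u_q)/r_q\big)=-4\pi F(-q\cdot x)\,\dirac_q .
\end{equation}

\subsection{Sketch of proof}

\subsubsection*{Conormal regularity and expansions}
We use coordinates and a frame carried by timelike geodesics. After a conformal inversion the equations are regular at null infinity. Energy estimates give bounds to all orders, and an iteration gives an expansion, as yet with no control of the logarithms (Sections~\ref{sec:eqs}--\ref{sec:phg}).

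\subsubsection*{Counting logarithms}
At each order there is a finite-dimensional space of free waves that could appear with additional logarithms. We detect them by residues at the light cone (Section~\ref{sec:res}). After a logarithmic change of gauge, these residues show that the terms with the most logarithms sum to \eqref{eq:h}, which does not radiate (Section~\ref{sec:log}).

\subsubsection*{The recursion}
The $C_n$ therefore belong to the second order of a perturbation series that begins with $h$. Their low harmonics are not fixed by the second-order equation, but by the solvability of the third-order one. We pair the latter with a plane wave, corrected for the field $h$. A parity argument converts the resulting boundary term into an integral over the exterior of the light cone, and this completes the integral over the null plane in \eqref{eq:B} (Section~\ref{sec:leading}).

\section{The equations in a geodesic gauge}\label{sec:eqs}

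\subsection{Frames and conformal inversion}

On the cone $\cC=\{t>r\}$ set
\[
\sigma=-x\cdot x,\qquad s=\log(\sigma/t),\qquad y=\mathbf x/t\in\BB,\qquad\varrho=1-|y|^2,
\]
where $\BB$ is the open unit ball. Then $x=e^s\varrho^{-1}(1,y)$ and $u=e^s/(1+|y|)$. The scaling vector field $V=x^\alpha\pa_\alpha$ equals $\pa_s$. We put $M=[0,\infty)_s\times\overline\BB$, $\Sigma=\{s=0\}$ and $\scri=\{\varrho=0\}$. Smoothness up to $\scri$ refers to the coordinates $(s,y)$.

Let $g=e\cdot e$ be a metric on part of $\cC$, with $e$ an $\mathbb R^{1+3}$-valued coframe. Let $\omega$ and $\cR$ be its connection and curvature forms, and let $R$, $W$ denote the frame components of the Riemann and Weyl tensors. With $\theta=e-dx-\omega x$, the structure equations read
\begin{equation}\label{eq:structure}
d\omega+\omega\wedge\omega=\cR,\qquad d\theta+\omega\wedge\theta=-\cR x .
\end{equation}
Thus $(\omega,\theta)$ is a connection with values in the Poincar\'e algebra. For a related formulation that is regular at null infinity, see N\"utzi \cite{Nutzi}.

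Let $\Omega=1/\sigma$ and $X=\Omega x=e^{-s}(1,y)$, so that $\Omega=-X\cdot X$. Let $I=1+2\Omega^{-1}XX^\flat$ be the reflection along $x$. Then $\tilde e=\Omega Ie$ is an orthonormal coframe for $\tilde g=\Omega^2g$. In this frame the rescaled Weyl tensor has components $\sW=\Omega^{-3}I^{\otimes4}W$.

\begin{lemma}\label{lemma:conformal}
\begin{enumerate}
\item $\tilde e=dX+\omega X+\Omega\theta+2X(X\cdot\theta)$, and $d\tilde e$ is a polynomial in $X,dX,\omega,\theta$.
\item Let $\mathcal W$ be the Weyl part of $\cR$, and $\Phi^a{}_b=\frac12\sW^a{}_{bcd}\,\tilde e^c\wedge\tilde e^d$. Then
\[
\mathcal W=\Omega\Phi+2(XX^\flat\Phi+\Phi XX^\flat),\qquad\mathcal Wx=-\Phi X .
\]
\item $\Omega^{-1}W$ is linear in $\sW$ with coefficients quartic in $X$. Where $\Omega=0$, this expression is annihilated by $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula for $\tilde e$ follows from $dX=\Omega I\,dx$ and $x\cdot\omega x=0$. When we differentiate it using \eqref{eq:structure}, the curvature terms are $\cR X-\Omega\cR x-2X(X\cdot\cR x)=0$. For $A$ in the Lorentz algebra we have $X^\flat AX=0$, so $\Omega IAI=\Omega A+2(XX^\flat A+AXX^\flat)$. Apply this once to $\mathcal W=\Omega I\Phi I$, and twice to $W=\Omega^3I^{\otimes4}\sW$.
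\end{proof}

\subsection{The data and the gauge}

Take smooth initial data on $\BB$ satisfying the constraints, and identify $\BB$ with $\Sigma\setminus\scri$. Choose a time-oriented orthonormal spacetime frame along the initial surface. The data then determine the pullbacks of $e,\omega,\theta$ to $\Sigma$, and the value of $\sW$ there.

\begin{definition}\label{def:data}
The data, with this frame, are \emph{admissible} if $\omega,\theta,\sW$ extend smoothly to $\overline\BB$ and $f$ has compact support in $\BB\times\HH$. Their \emph{size} is the sum of the $H^9$ norms of $\omega,\theta,\sW,f$.
\end{definition}

From each point $x$ of the initial surface launch the geodesic with velocity $x^ae_a$. Give the coordinates $(s,y)$ to its point with affine parameter $e^s-1$, and extend the frame by parallel transport. Then $e(V)=x$, and
\begin{equation}\label{eq:gauge}
\iota_V\omega=0,\quad\iota_V\theta=0,\qquad\Lie_V\omega=\iota_V\cR,\quad\Lie_V\theta=-(\iota_V\cR)x .
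\end{equation}
We call this a \emph{geodesic gauge}.

The divergence of the rescaled Weyl tensor with respect to $\tilde g$ is $\Omega^{-1}$ times the divergence of the Weyl tensor with respect to $g$, and the latter is linear in $\nabla T$. These equations imply a system with principal part $\tilde\nabla_0+A^i\tilde\nabla_i$, where the $A^i$ are constant symmetric matrices with $|A^i\xi_i|\le|\xi|$; see \cite{Fr96}. Put
\[
\vartheta=e^{-s}\theta,\qquad\psi=e^{-4s}\sW .
\]
By Lemma~\ref{lemma:conformal}(1), for small $(\omega,\vartheta)$ the operator acting on $\psi$ has the form $\pa_s+\mathsf A^i\pa_{y^i}+\mathsf B$. Its coefficients and its symmetrizer are smooth functions of $(y,\omega,\vartheta)$ up to $\scri$. For $\omega=\vartheta=0$ it is
\begin{equation}\label{eq:model}
\mathsf P=\pa_s+4+(y^i-A^i)\pa_{y^i}.
\end{equation}

\subsection{The Vlasov equation}

For a momentum with frame components $p$, set $v=\mathbf p/p^0$ and $w=e^s(v-y)$. We work where $w$ is bounded and $y,v$ lie in a fixed compact ball in $\BB$. In this section and the next, $O(F_1,\dots)$ denotes a linear combination of the $F_i$ with coefficients smooth in $(e^{-s},y,w,\omega,\vartheta)$, and $\langle F\rangle$ denotes an integral $\int O(F)\,dw$. Thus $T=e^{-3s}\langle f\rangle$. By \eqref{eq:gauge} and Lemma~\ref{lemma:conformal},
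\begin{equation}\label{eq:system}
\begin{gathered}
\pa_s\omega=O(\psi)+e^{-s}\langle f\rangle,\qquad(\pa_s+1)\vartheta=O(\psi)+e^{-s}\langle f\rangle,\\
(\pa_s+\mathsf A^i\pa_{y^i}+\mathsf B)\psi=O(e^{3s}\nabla T).
\end{gathered}
\end{equation}

Parametrize a geodesic by $s$. Then $x+(\pa_ix+\omega_ix+\theta_i)y'^i$ is parallel to $(1,v)$, and $p'=-\omega_iy'^ip$. So $y'$ and $v'$ are smooth functions of $(y,v,\omega,\vartheta)$ that vanish when $v=y$. If $\vartheta=0$, then to first order in $y'$ we have $v-y=y'+\mathsf d$ and $v'=-\mathsf d$, where $\mathsf d$ is the displacement of $y$ under the infinitesimal Lorentz transformation $\omega_iy'^i$. Hence $v'-y'=-(v-y)$ to first order, and the Vlasov equation takes the form
\begin{equation}\label{eq:vlasov}
\cX f=0,\qquad\cX=\pa_s+O(e^{-s})\cdot\pa_y+O(e^{-s},\vartheta)\cdot\pa_w .
\end{equation}

To avoid losing a derivative in $\nabla T$ we use Jacobi fields, as Taylor \cite{Taylor} did for massless particles. Let $\alpha$ and $\beta$ be the horizontal and vertical gradients of $f$. For a Jacobi field $Y$ of unit speed geodesics, $\alpha\cdot Y+\beta\cdot\dot Y$ is constant, the dot being the covariant derivative in proper time. Therefore $\dot\beta=-\alpha$ and $\dot\alpha=R(\beta,p)p$. Let $\zeta=\beta-(x\cdot p)\alpha$. Along a geodesic with tangent $\dot\gamma$, the derivative of $x\cdot p$ is $-1-p\cdot\theta(\dot\gamma)$, so
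\[
\dot\zeta=(p\cdot\theta(\dot\gamma))\,\alpha-(x\cdot p)\,\dot\alpha .
\]
Set $\hat R=e^{2s}R=O(\psi)+e^{-s}\langle f\rangle$. Both $x\cdot p$ and the $s$-derivative of proper time are $e^s$ times nonvanishing smooth functions. Hence
\begin{equation}\label{eq:jacobi}
\begin{aligned}
\cX\alpha&=O(e^{-s}\omega)\alpha+O(\hat R)(\alpha,e^{-s}\zeta),\\
\cX\zeta&=O(e^{-s}\omega)\zeta+O(\vartheta)\alpha+O(\hat R)(e^s\alpha,\zeta).
\end{aligned}
\end{equation}
Finally $\nabla T=\int\alpha\otimes p\otimes p\,dp$. We substitute $\alpha=(\beta-\zeta)/(x\cdot p)$ and integrate the first term by parts in $p$. This gives
\begin{equation}\label{eq:source}
e^{3s}\nabla T=e^{-s}\big(\langle f\rangle+\langle\zeta\rangle\big).
\end{equation}

\section{Global existence and conormal regularity}

\begin{proposition}\label{prop:existence}
Under the hypotheses of Theorem~\ref{mainthm}, the solution exists in the geodesic gauge on all of $M\setminus\scri$. The quantities $\omega$, $e^{s/2}\vartheta$, $e^{s/2}\psi$ and $f$ are small in $C^2$ and smooth up to $\scri$, and all their derivatives in $(s,y,w)$ are bounded. On the support of $f$, $w$ is bounded and $y,v$ stay in a compact subset of $\BB$.
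\end{proposition}

\begin{proof}
Put $\hat\zeta=e^{-s/2}\zeta$, $\hat\psi=e^{s/2}\psi$, $\hat\vartheta=e^{s/2}\vartheta$ and $U=(\omega,f,\alpha,\hat\zeta,\hat\psi,\hat\vartheta)$. We make the bootstrap assumption $\|U(s)\|_{H^8}\le\kappa$. The support property holds for free particles in Minkowski space. The coefficients in \eqref{eq:vlasov} have Lipschitz constant at most $Ce^{-s/2}$, and they differ from the Minkowskian ones by at most $C\kappa e^{-s/2}$. By Gronwall's inequality the support property therefore persists, say with $\varrho>\varrho_0$.

We first exhaust $M\setminus\scri$ by compact sets. Lemma~\ref{lemma:conformal} gives $d\Omega=-2X\cdot\tilde e-2\Omega X\cdot\theta$. The form $X\cdot\tilde e$ is dual to $-V$, and $\iota_V\theta=0$, so
\[
|d\Omega|^2_{\tilde g}=-4\Omega\big(1-\Omega|X\cdot\theta|_{\tilde g}^2\big)<0\quad\text{off }\scri .
\]
The covector $ds$ is also timelike. Let $\varpi(\varrho)$ be smooth and concave, equal to $\varrho$ near $0$ and constant for $\varrho\ge\varrho_0$. Then $d\log(e^{-2s}\varpi)$ is a convex combination of $d\log\Omega$ and $-2ds$. So the sets $M_a=\{e^{-2s}\varpi\ge a\}$, $a>0$, have smooth spacelike future boundaries. Their nonempty slices are balls containing $\{\varrho\ge\varrho_0\}$, so Sobolev constants are uniform. By local existence \cite{Ringstrom}, a solution that is smooth up to the future boundary of $M_a$ extends beyond it. It thus suffices to improve the bootstrap assumption, and to bound all derivatives, on $M_a$ uniformly in $a$. All boundary terms in the energy identities below have a favorable sign.

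Let $G$ stand for smooth functions of $e^{-s/2},y,w,U,\langle f\rangle$ that vanish with $U$. By \eqref{eq:system}--\eqref{eq:source},
\begin{gather*}
\pa_s\omega=e^{-s/2}G,\qquad\cX f=0,\qquad\cX\alpha=e^{-s/2}G,\\
(\cX+\tfrac12)\hat\zeta=O(\hat\psi)\alpha+e^{-s/2}G,\qquad(\pa_s+\tfrac12)\hat\vartheta=O(\hat\psi)+e^{-s/2}G,\\
(\pa_s+\mathsf A^i\pa_{y^i}+\mathsf B-\tfrac12)\hat\psi=\langle\hat\zeta\rangle+e^{-s/2}G .
\end{gather*}
Let $\pa^j$ be the full tensor of derivatives of order $j$ in $(y,w)$, and set
\[
E_j=\|\pa^j(\omega,f,\alpha)\|,\qquad F_j=\|\pa^j\hat\zeta\|+b\|\pa^j\hat\psi\|+b^2\|\pa^j\hat\vartheta\| .
\]
These are $L^2$ norms, and that of $\hat\psi$ is defined with the symmetrizer.

The operator \eqref{eq:model} damps the $L^2$ norm at the rate $4-\frac32$. Since $\pa_l\mathsf A^i-\delta^i_l$ is bounded by $C\kappa$, the $j$ commutator terms in which one derivative falls on $\mathsf A^i$ add at least $j(1-C\kappa)\ge0$ to this rate. So $\pa^j\hat\psi$ is damped at a rate at least $2-C\kappa$. Apart from terms with a factor $e^{-s/2}$, the three parts of $F_j$ are coupled only as follows: $\pa^j\hat\psi$ drives $\pa^j\hat\zeta$ with coefficient $C\kappa$, while $\pa^j\hat\zeta$ drives $\pa^j\hat\psi$, and $\pa^j\hat\psi$ drives $\pa^j\hat\vartheta$, with coefficient $C$. These constants are \emph{independent of $j$}. Choosing first $b$ and then $\kappa$ small, we obtain for all $j$
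\begin{align*}
E_j'&\le C_je^{-s/2}(E_j+F_j+L_j),\\
F_j'+\tfrac14F_j&\le C_j(E_j+e^{-s/2}F_j+L_j),
\end{align*}
where the constant $L_j$ bounds the remaining Leibniz terms. By the Sobolev and Moser inequalities, we may take $L_j=\kappa^2+\sup_s\|U\|_{H^{j-1}}$ for $1\le j\le8$, and $L_0=\kappa^2$. For $j\ge9$, $L_j$ depends only on $\sup_s\|U\|_{H^{j-1}}$.

The second inequality bounds $F_j(s)$ by a multiple of $F_j(0)+L_j+\sup_{[0,s]}E_j$. The first then gives $E_j+F_j\le C_j(E_j(0)+F_j(0)+L_j)$. By induction, $\|U\|_{H^8}\le C(\|U(0)\|_{H^8}+\kappa^2)$, which closes the bootstrap, and all higher norms are bounded. The equations bound the $s$-derivatives.
\end{proof}

\section{Polyhomogeneity and the radiation field}\label{sec:phg}

\subsection{Changes of gauge}

Let $L$ be a Lorentz-valued and $\xi$ a vector-valued function, both smooth up to $\scri$, with $L-1$ and $e^{-s}\xi$ small in $C^1$. We may pass to the coordinates $x'=Lx+\xi$ and the coframe $Le$. Then
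\begin{equation}\label{eq:change}
\begin{gathered}
\omega'=L\omega L^{-1}-dL\,L^{-1},\qquad\theta'=L\theta-d\xi-\omega'\xi,\\
X'=\frac{LX+\Omega\xi}{1-2LX\cdot\xi-\Omega\,\xi\cdot\xi}.
\end{gathered}
\end{equation}
So $s'-s$, $y'$ and $t'/t$ are smooth functions of $(y,L,e^{-s}\xi)$, and $\scri$ is preserved. If $L=1$ and $\xi=0$ on $\scri$, the change fixes $\scri$ pointwise. It then also preserves $tR|_\scri$ and the pullbacks of $\omega,\theta$ to $\scri$. From now on we consider only large $s$.

By Proposition~\ref{prop:existence}, $\omega$ tends to a small smooth connection $\omega_\infty$ on $\overline\BB$, which is flat by \eqref{eq:structure}. Write $\omega_\infty=L^{-1}dL$ with $L=L(y)$, and apply \eqref{eq:change} with $\xi=0$. This preserves $V$, the conditions \eqref{eq:gauge}, and the bounds of the proposition. We may therefore assume that $\omega_\infty=0$.

\subsection{The expansion}

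Let $\cA^a$ be the space of smooth functions all of whose derivatives are bounded by multiples of $e^{-as}$. Let $\cP^a$ be the sum of $\cA^a$ and the span of the terms $e^{-ns}s^jF$, with $n\ge1$, $j\ge0$ integers and $F$ smooth and independent of $s$. We say that such a term has \emph{weight} $n$.

\begin{lemma}\label{lemma:model}
Let $a>0$ not be an integer, and let $\psi$ be smooth. If $\mathsf P\psi\in\cP^a$, or if $(\pa_s+n)\psi\in\cP^a$ for an integer $n\ge1$, then $\psi\in\cP^a$.
\end{lemma}

\begin{proof}
The second case follows by integration. In the first, choose a product $Q$ of factors $\pa_s+n$ such that $Q\mathsf P\psi\in\cA^a$. We have $\pa_y^j\mathsf P=(\mathsf P+j)\pa_y^j$, and $\mathsf P+j$ damps the $L^2$ norm at the rate $j+\frac52$. Hence $Q\pa_y^j\psi\in\cA^a$ for large $j$, and so $\pa_y^j\psi\in\cP^a$. At $y=0$ the equation gives
\[
(\pa_s+4+l)\pa_y^l\psi=A^i\pa_{y^i}\pa_y^l\psi+\pa_y^l\mathsf P\psi .
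\]
By downward induction on $l$, all $\pa_y^l\psi(s,0)$ lie in $\cP^a$. Taylor's formula in $y$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:phg}
The limit $f_\infty=\lim_{s\to\infty}f$ exists, and $\omega,\vartheta,\psi,f-f_\infty$ lie in $\cP^a$ for every $a$.
\end{proposition}

\begin{proof}
All four lie in $\cA^{1/2}$ by \eqref{eq:system} and \eqref{eq:vlasov}. Suppose that they lie in $\cP^a$, where $a\in\frac14+\frac12\mathbb N$. Products of two of them, or of their derivatives, then lie in $\cP^{a+1/2}$. So does $e^{3s}\nabla T$, as we see by differentiating $T=e^{-3s}\langle f\rangle$. Hence $\mathsf P\psi\in\cP^{a+1/2}$, and Lemma~\ref{lemma:model} gives $\psi\in\cP^{a+1/2}$. The same follows for $\omega$ and $\vartheta$ from \eqref{eq:system}, and then for $f-f_\infty$ from \eqref{eq:vlasov}.
\end{proof}

\subsection{The radiation field}\label{sec:radfield}

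The metric $t^{-2}g=e^{2s}\tilde g$ is smooth and nondegenerate up to $\scri$. Write $k=(1,y)$ on $\scri$. By Lemma~\ref{lemma:conformal}(2), $\pa_s(\omega k)=0$ there, so $\omega k=0$. By part (1), $e^s\tilde e$ pulls back to $dk$ modulo multiples of $k$. Thus $t^{-2}g$ induces the round metric on $\scri$. The gradient of $1/t=e^s\Omega$ on $\scri$ is $2e^{-s}V=\pa_u$. Therefore $(u,k)$ are Bondi coordinates, and $\scri$ is complete to the future.

By Lemma~\ref{lemma:conformal}(3), $e^stR$ lies in every $\cP^a$, and $tR|_\scri$ is a Weyl tensor annihilated by $k$. We define the \emph{waveform} by
\begin{equation}\label{eq:waveform}
-\tfrac12\pa_u^2C=tR_{0\ve0\ve}\big|_\scri,\qquad C\to0\text{ as }u\to\infty .
\end{equation}
We will see that the right side is $O(u^{-3})$, so that this makes sense.

\section{Residues at the light cone}\label{sec:res}

Fix a function $\Lambda$ with $\Lambda-s\in C^\infty(\overline\BB)$ and $\Lambda=\log u$ near $\scri$. We say that a function on $\cC$, or near $\pa\cC$, has \emph{degree} $-m$ if it is a finite sum of terms
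\[
t^{-m}\varrho^{-i}F(y)\,\Lambda^a(\log t)^b,\qquad F\in C^\infty(\overline\BB).
\]
On such functions $N=V+m$ is nilpotent. It is a derivation, and it commutes with Cartesian derivatives. The function is \emph{homogeneous} if $N$ kills it, and \emph{regular} if it has the form $t^{-m}F(y)$. Tensors are described by their Cartesian components.

At $\pa\cC$ a function of degree $-m$ has a formal expansion in the monomials $u^ir^{-m-i}(\log u)^a(\log r)^b$, with coefficients that are smooth in $k$. Its \emph{polar part} consists of the terms with $i<0$. On these expansions $N=N_u+N_r$, where $N_u$ and $N_r$ differentiate with respect to the symbols $\log u$ and $\log r$. Both commute with Cartesian derivatives.

For a function of degree $-4$, let $\Res$ be the integral over the sphere of the coefficient of $u^{-1}r^{-3}$, without logarithms. For a vector field $J$ of degree $-3$, set
\[
Q_u(J)=\Res\big(J(du)/u\big),\qquad Q_r(J)=\Res\big(J(dr)/r\big).
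\]
Note that $Q_r(J)=0$ if $J$ has no polar part. For $F$ homogeneous of degree $-4$ and $\mathcal U$ conic, let $\int^\times_{\mathcal U}F$ be the integral over $\mathcal U\cap S^3$. Thus $\int_\cC^\times F=\int_\BB F(1,y)\,dy$. Finally, let $\chi=-k\cdot x$ for a fixed $k$, and let $\mathcal D=\{\chi>0\}\setminus\cC$.

\begin{lemma}\label{lemma:flux}
Let $J$ have degree $-3$.
\begin{enumerate}
\item $\Res\dv J=Q_u(N_uJ)+Q_r(N_rJ)$.
\item If $J$ is homogeneous on $\cC$, and $\dv J$ is regular near $\pa\cC$, then $\int_\cC^\times\dv J=Q_r(J)-Q_u(J)$. Here $J$ may be a distribution away from $\pa\cC$.
\item If $J$ is smooth and homogeneous on $\{x\cdot x\ge0\}\setminus0$, and $J(-x)=-J(x)$, then $\int^\times_{\mathcal D}\dv J=Q_u(J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\dv J=\pa_uJ^u+r^{-2}\pa_r(r^2J^r)+\dv_{S^2}J$. In (2), homogeneity gives $\dv J=\pa_i(J^i-x^iJ^0)$ on $t=1$. The integral over a ball is thus the integral of $ur^3(J^r/r-J^u/u)$ over the angles at its boundary. Take the constant term as the radius tends to $1$.

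For (3), extend $J$ to a smooth, odd, homogeneous field on $\mathbb R^4\setminus0$. Then $\dv J$ is even and has integral zero over $S^3$, hence also over the hemisphere $\chi>0$. By (2), the part of this integral over $\cC$ is $-Q_u(J)$.
\end{proof}

For a scalar $\varphi$ of degree $-m$, $m\ge2$, we write $Q_u(\varphi)$ and $Q_r(\varphi)$ for the charges of the current $\chi^{m-2}\nabla\varphi-\varphi\nabla\chi^{m-2}$. They are functions of $k$; those of the first kind are versions of the Newman--Penrose constants \cite{NP}. By Lemma~\ref{lemma:flux}(1),
\begin{equation}\label{eq:conserved}
N_r\varphi=0\ \text{ and }\ \Box\varphi\text{ regular near }\pa\cC\quad\Longrightarrow\quad Q_u(N_u\varphi)=0 .
\end{equation}
Near $\pa\cC$ the function $u_q/u$ is regular and positive. Applying \eqref{eq:conserved} to derivatives of $u_q^{-i}\log u_q/r_q$, and using \eqref{eq:LW}, we get
\begin{equation}\label{eq:coulomb}
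Q_u\big(\pa^\alpha(u_q^{-i}/r_q)\big)=0 .
\end{equation}

We call $\varphi$ \emph{outgoing} if its polar part has the form $\sum_{j=0}^{m-2}a_j(k)u^{j+1-m}r^{-j-1}$, and we then put $\rad\varphi=a_0$.

\begin{lemma}\label{lemma:polar}
Let $\varphi$ be outgoing of degree $-m$, with $N_u\varphi=0$ and $\Box\varphi$ regular near $\pa\cC$. Then $\rad\varphi$ is a homogeneous polynomial of degree $m-2$ in $k$, it determines the polar part, and $Q_r(\varphi)=-4\pi\rad\varphi$.

Suppose in addition that $\varphi$ is homogeneous, $t\varphi$ is smooth up to $\scri$, and $\Box\varphi=0$ on $\cC$. If $\rad\varphi=0$ or $Q_u(\varphi)=0$, then $\varphi=0$.
\end{lemma}

\begin{proof}
The polar part of $\Box\varphi$ vanishes, which means that
\[
2(j+1)(j+2-m)a_{j+1}+\big(\Delta_{S^2}+j(j+1)\big)a_j=0,\qquad0\le j\le m-2 .
\]
So $a_0$ determines the $a_j$, and it contains only harmonics $\ell\le m-2$. These are spanned by the functions $(-q\cdot k)^{m-2}=\rad(u_q^{1-m}/r_q)$. Since $Q_r$ depends only on the polar part, it suffices to evaluate it on $u_q^{1-m}/r_q$. By Lemma~\ref{lemma:flux}(2), \eqref{eq:LW} and \eqref{eq:coulomb}, the value is $-4\pi(-q\cdot k)^{m-2}$.

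Under the additional hypotheses $Q_u(\varphi)=Q_r(\varphi)$, so in either case $\varphi$ is regular. Its restriction to $\HH$ then tends to zero at infinity and satisfies $\Delta_\HH\varphi=m(m-2)\varphi$. It vanishes by the maximum principle.
\end{proof}

\begin{lemma}\label{lemma:typeN}
Let $W(k)$ be a Weyl tensor annihilated by the null vector $k=o\bar o$, whose components are homogeneous polynomials of degree $d$ in $k$. Then its Weyl spinor is $\phi\,o_Ao_Bo_Co_D$, with $\phi$ a polynomial of bidegree $(d-4,d)$ in $(o,\bar o)$. In particular $W=0$ if $d\le3$.
\end{lemma}

\begin{proof}
The Weyl spinor has this form pointwise. Both $\phi o_0^4$ and $\phi o_1^4$ are polynomials of bidegree $(d,d)$, so unique factorization gives the claim.
\end{proof}

\section{A logarithmic change of gauge}\label{sec:log}

A subscript $n$ now denotes the term of weight $n$ in the expansion of a field. The terms $e_n$, $\theta_n$, $g_n$ have degree $-n$, the term $\omega_n$ has degree $-n-1$, and $R_n,T_n$ have degree $-n-2$. All are killed by $N_r$, and $tR_n$ is smooth up to $\scri$.

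We call a term $F_n$ \emph{tame} if $N^{n-1}F_n$ is regular. It then has at most $n-1$ logarithms. Cartesian derivatives of tame terms are tame. If $F$ is a product of at least two tame terms, of total weight $n$, then $N^{n-2}F$ is regular.

By \eqref{eq:LW}, the coefficients in \eqref{eq:h} satisfy $\cE_1h^{(j)}=8\pi T^{(j)}$, where
\[
T^{(j)}=\frac1{j!}\int q\otimes q\,(-c(q)\cdot\pa)^j\dirac_q\,d\mu(q).
\]

\subsection{The curvature}

Let $d\mathfrak m$ be the finite measure that $f$ induces on the set of particle world lines, and let $\lambda$ be proper time. By Liouville's theorem, for test functions $\varphi$,
\begin{equation}\label{eq:liouville}
\int\varphi\,|g|^{1/2}T^{\alpha\beta}\,d^4x=\int d\mathfrak m\int\dot x^\alpha\dot x^\beta\varphi(x(\lambda))\,d\lambda .
\end{equation}
On the support of the matter, $t$ is comparable to $\lambda$, and the Cartesian components of $e-dx$ and $\omega$ are $O(t^{-1/2})$ and $O(t^{-3/2})$. Hence the frame momentum, $\dot x$ and $x/\lambda$ converge uniformly to a common limit $p$, the \emph{final momentum}. Let $\mu$ be the image of $d\mathfrak m$ under $p$. Testing \eqref{eq:liouville} with $\varphi(\delta x)$ and letting $\delta\to0$ shows that $T_1=T^{(0)}$. Since $T_1$ is smooth, so is $\mu$.

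\begin{lemma}\label{lemma:curvature}
Let $n\ge1$. Suppose that the terms of $e,\omega,R$ of weights $1,\dots,n-1$ are tame, and that $N^{n-1}T_n=(n-1)!\,T^{(n-1)}$. Then
\[
N^{n-1}R_n=(n-1)!\,\Riem h^{(n-1)} .
\]
\end{lemma}

\begin{proof}
The Bianchi identities give a wave equation for the curvature whose linearization is \eqref{eq:boxriem}. At weight $n$ it reads
\begin{equation}\label{eq:wave}
\Box R_n=-16\pi\Riem\bar T_n+G_n,
\end{equation}
where $G_n$ is a sum of products of derivatives of terms of lower weight. Thus $G_1=0$, and $N^{n-2}G_n$ is regular for $n\ge2$. The difference $\varphi$ of the two sides in the lemma therefore solves $\Box\varphi=0$ on $\cC$.

Suppose that $\varphi\ne0$, and let $N^j\varphi$ be its last nonzero iterate. This is homogeneous and outgoing. If $n+j\ge2$, then \eqref{eq:conserved}, applied to $N^{n+j-2}R_n$, and \eqref{eq:coulomb} give $Q_u(N^j\varphi)=0$. This contradicts Lemma~\ref{lemma:polar}. If $n=1$ and $j=0$, then $\rad\varphi$ is a polynomial of degree $1$. Since $h^{(0)}$ is regular, $\rad\varphi=\rad R_1$, which is a Weyl tensor annihilated by $k$. It vanishes by Lemma~\ref{lemma:typeN}, again contradicting Lemma~\ref{lemma:polar}.
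\end{proof}

\subsection{The new gauge}

The lemma gives $R_1=\Riem h^{(0)}$. By \eqref{eq:gauge}, $\omega_1=-\iota_V\cR_1$ is regular. A direct computation from \eqref{eq:h} gives
\begin{equation}\label{eq:gamma}
\Gamma[h^{(0)}](x,x)=c+2P,
\end{equation}
where $c$ is extended to be homogeneous of degree $0$. So $c$ is regular, and \eqref{eq:c} shows that \emph{$c$ vanishes on $\scri$}.

View $\Gamma=\Gamma[h^{(0)}]$ as a matrix of one-forms. Then $\cR_1=d\Gamma$ and $\iota_V\cR_1=-\Gamma-d\iota_V\Gamma$, so that $\Lie_V\theta_1=-(\iota_V\cR_1)x=dc$. Thus $\theta_1-\Lambda\,dc$ is a smooth one-form on $\overline\BB$. We remove the logarithm by applying \eqref{eq:change} with
\[
L=1,\qquad\xi=\Lambda c .
\]
This follows the device of \cite{BVW}, where a logarithmic change of coordinates removes the long-range term at the cost of logarithms in lower-order coefficients. The normalization $c|_\scri=0$ is the radiative frame of \cite{BC1}. It makes $c\,d\Lambda$ regular. Hence the new $\theta_1$ is regular, and $\iota_V\theta_1=-c$. Since $\Gamma[g_1]^a_{\alpha\beta}=\pa_\alpha(e_1)^a_\beta+(\omega_1)_\alpha{}^a{}_\beta$, we now have
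\begin{equation}\label{eq:gamma2}
\Gamma[g_1](x,x)=-e_1(V)=c .
\end{equation}

Next, for $n=2,3,\dots$ in turn, we solve $Vl_n=\iota_V\omega_n$ and $V\xi_n=\iota_V\theta_n$, with $l_n$ and $\xi_n$ of degrees $-n$ and $1-n$. This can be done uniquely because these degrees are nonzero. We then apply \eqref{eq:change} with $L=\exp l_n$ and $\xi=\xi_n$. After finitely many steps,
\begin{equation}\label{eq:newgauge}
\iota_V\omega=0,\qquad\iota_V\theta=-c
\end{equation}
hold through any prescribed weight. Each statement below involves only finitely many weights, so we assume \eqref{eq:newgauge}.

These changes preserve the existence of expansions for $\omega$, $\vartheta$ and $e^stR$. By induction, $\iota_V\omega$ and $\iota_V\theta$ vanish on $\scri$ at each stage, and each change is trivial on $\scri$. So the waveform and $\mu$ are unchanged.

\subsection{The particles}

\begin{lemma}\label{lemma:particles}
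Suppose that $g_1,\dots,g_n$ are tame. Then, uniformly over the particles,
\begin{equation}\label{eq:trajectory}
x(\lambda)=\lambda p+c(p)\log\lambda+\sum_{i=1}^n\lambda^{1-i}x_i(\log\lambda)+O(\lambda^{1/2-n}),
\end{equation}
where $x_i$ is a polynomial of degree at most $i-1$ with bounded coefficients. The expansion may be differentiated twice. Moreover $N^nT_{n+1}=n!\,T^{(n)}$.
\end{lemma}

\begin{proof}
We integrate $\ddot x=-\Gamma(\dot x,\dot x)$. The bound $\Gamma=O(t^{-2})$ gives $\dot x=p+O(\lambda^{-1})$. By \eqref{eq:gamma2} it follows that $\ddot x=-c(p)\lambda^{-2}+O(\lambda^{-5/2})$, which is the case $n=1$.

Let $n\ge2$. By induction, the known terms of $x/\lambda$ and $\dot x$ have the form $\lambda^{-i}(\log\lambda)^j$ with $j\le i$. The term of weight $i\le n$ in $\Gamma$ has at most $i-1$ logarithms. So Taylor's formula determines $\ddot x$ modulo $O(\lambda^{-n-3/2})$, and the coefficient of $\lambda^{-n-1}$ has at most $n-1$ logarithms. Two integrations do not increase this number.

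Now test \eqref{eq:liouville} with $\varphi(\delta x)$. The curve $\delta x(\lambda/\delta)$ equals $\lambda p+\delta\log(1/\delta)\,c(p)$, plus terms $\delta^i\log^j(1/\delta)$ with $j<i$, plus $O(\delta^{n+1/2})$. Comparing the terms $\delta^n\log^j(1/\delta)$ with $j\ge n$ gives the last claim for $|g|^{1/2}T^{\alpha\beta}$. Passing to frame components adds only products, which are killed by $N^n$.
\end{proof}

\begin{proposition}\label{prop:tame}
In the gauge \eqref{eq:newgauge}, all $\omega_n,\theta_n,R_n$ are tame, and $N^{n-1}R_n=(n-1)!\Riem h^{(n-1)}$.
\end{proposition}

\begin{proof}
We have seen this for $n=1$. If it holds below weight $n\ge2$, then Lemmas~\ref{lemma:particles} and \ref{lemma:curvature} give the statement about $R_n$. By \eqref{eq:structure} and \eqref{eq:newgauge},
\[
(N-n)\omega_n=(\iota_V\cR)_n,\qquad(N+1-n)\theta_n=-(\iota_V\cR)_nx-\omega_{n-1}c .
\]
The right sides are tame, and the inverses of $N-n$ and $N+1-n$ preserve tameness.
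\end{proof}

Regular terms do not contribute to $tR|_\scri$. So $R_1$ contributes nothing, and $R_{n+1}$ contributes $u^{-n-2}$ times a polynomial of degree at most $n-1$ in $\log u$. Integrating \eqref{eq:waveform} proves \eqref{eq:expansion}.

\section{The leading logarithms}\label{sec:leading}

\subsection{The first coefficient}

Let
\[
b=-\int(4q\otimes q+2\eta)\,(c(q)\cdot\pa)\frac{\log u_q}{r_q}\,d\mu(q).
\]
Then $N_ub=h^{(1)}$. By Proposition~\ref{prop:tame} and \eqref{eq:wave}, Lemma~\ref{lemma:polar} applies to $R_2-\Riem b$. Hence $\rad(R_2-\Riem b)$ is a quadratic polynomial in $k$.

At fixed $u$ we have $b=H/(ur)+O(r^{-2})$, where $\bar H=-4\int q\otimes q\,\frac{k\cdot c}{k\cdot q}\,d\mu$. So $\rad\Riem b$ is a constant multiple of $k\wedge H\wedge k$. Adding the constant tensor $2\int(c\otimes q+q\otimes c)\,d\mu$ to $\bar H$ changes this by a quadratic polynomial. By antisymmetry in \eqref{eq:c}, $\int c\wedge q\,d\mu=0$. The modified $\bar H$ is therefore annihilated by $k$, and the modified $k\wedge H\wedge k$ is a Weyl tensor annihilated by $k$. So is $\rad R_2$. By Lemma~\ref{lemma:typeN} the two agree, which proves \eqref{eq:C1}.

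\subsection{A perturbation series}

For a tame expansion $F\sim\sum_{n\ge1} F_n$, define the formal power series
\[
F^\sharp=\sum_{n,j}\delta^{n-j}\nu^j\,\frac{N^jF_n}{j!}.
\]
This is the result of rescaling $x$ to $x/\delta$ and writing $\nu$ for $\delta\log(1/\delta)$. The operation respects products and derivatives, and $NF^\sharp=\delta\pa_\nu F^\sharp$. We set
\[
D_u=\pa_\nu,\qquad D_r=-2P\cdot\pa,\qquad D=D_u+D_r,
\]
and we write
\[
\mathsf R\tau=4\int\dirac(u+k\cdot x)\,\tau(\ve,\ve)\,d^4x,\qquad \mathsf C=\sum_{n\ge1}C_n\nu^{n-1}u^{-n}.
\]
We say that a symmetric tensor $b$ \emph{has waveform} $F(u,k,\ve)$ if $\Riem b$ is outgoing, and the $r^{-1}$ term of $(\Riem b)_{0\ve0\ve}$ in the direction $k$ is $-\frac1{2r}\pa_u^2F$.

\begin{proposition}\label{prop:series}
There is a formal metric $\eta+\delta h_1+\delta^2h_2+\cdots$ on $\cC$, in which the coefficient of $\nu^j$ in $h_i$ has degree $-i-j$, with the following properties.
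\begin{enumerate}
\item $h_1=h$, and the vacuum equations hold near $\pa\cC$.
\item $Nh_{i+1}=Dh_i$, $\ N_uh_{i+1}=D_uh_i$, and $N_rh_{i+1}=D_rh_i$.
\item $h_2$ has waveform $\mathsf C$.
\item $\cE_1h_2=8\pi\tau$, where $\tau=\mathcal T-\frac1{8\pi}\cE_2(h,h)$ and $\mathcal T$ is supported in $\cC$, away from $\pa\cC$. If this formula is used to define $\tau$ on $\{\chi>0\}$, then $\mathsf R\tau$ is the series \eqref{eq:B}.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $g^\sharp=\eta+\delta h'+O(\delta^2)$. By Proposition~\ref{prop:tame}, the coefficients of $h'$ are regular and $\Riem h'=\Riem h$. Hence $h'-h=\Lie_\xi\eta$, where $\xi=\sum\nu^j\xi^{(j)}$ is obtained by integrating $\pa\pa\xi=\Gamma[h'-h]$ twice. A closed regular one-form of degree $-m$, $m\ge2$, has a regular primitive, namely its contraction with $V/(1-m)$. So we may take all $\pa\xi^{(j)}$, and the $\xi^{(j)}$ with $j\ge1$, to be regular. For $j=0$ the function $V\xi^{(0)}$ is constant. By \eqref{eq:gamma} and \eqref{eq:gamma2} it equals $-x^\alpha x^\beta\pa_\alpha\pa_\beta\xi^{(0)}=2P$. Thus $\xi^{(0)}-2P\log t$ is regular.

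Define the new metric $\hat g$ by $g^\sharp=\Xi^*\hat g$, where
\[
\Xi(x)=x+\delta\,\xi(x;\nu+\delta\Lambda).
\]
Then (1) holds. The three derivations $N-\delta\pa_\nu$, $N_u-\delta\pa_\nu$ and $N_r$ commute with Cartesian derivatives and kill $g^\sharp$. They map $\Xi-x$ to $2\delta P$, $0$ and $2\delta P$ respectively. By the chain rule they map $\hat g$ to $\delta D_r\hat g$, $0$ and $\delta D_r\hat g$. This is (2).

The tensor $\Riem h_2$ differs from the coefficient of $\delta^2$ in $R^\sharp$ by terms that are bilinear in $\xi$, $h$, the first-order parts of $e^\sharp$ and $R^\sharp$, and their derivatives. These terms have no polar part, so (3) follows from \eqref{eq:waveform}.

For (4), rescale \eqref{eq:trajectory} and apply $\Xi$. This gives formal geodesics of $\hat g$ of the form $\hat x=\lambda p+\nu c(p)+\delta z+O(\delta^2)$. Their equation at first order is $\ddot z=-\Gamma[h](\lambda p+\nu c)(p,p)$, and each coefficient of $\dot z$ tends to zero. So $\dot z$ is given by \eqref{eq:z}. By \eqref{eq:liouville},
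\[
\cE(\hat g)=8\pi\delta\int d\mathfrak m\int\dot{\hat x}\otimes\dot{\hat x}\ \dirac(x-\hat x(\lambda))\,d\lambda .
\]
Let $\mathcal T$ be the coefficient of $\delta$ in the double integral. The operator $\mathsf R$ maps that integral to $-4\int(\ve\cdot\dot{\hat x})^2(k\cdot\dot{\hat x})^{-1}d\mathfrak m$, evaluated where $u+k\cdot\hat x=0$. The coefficient of $\delta$ here is the first term of \eqref{eq:B}.
\end{proof}

\subsection{Corrected plane waves}

Fix $n\ge2$, $k$ and $\ve$. The plane wave $\Pi_0=\chi^{n-1}\ve\otimes\ve$ solves $\cE_1\Pi_0=0$. We call a function on $\{x\cdot x\ge0\}\setminus0$ \emph{twisted} if it is smooth, homogeneous of some degree $d$, and satisfies $F(-x)=(-1)^{d+1}F(x)$. Derivatives of twisted functions are twisted. The $h^{(j)}$ are twisted.

\begin{lemma}\label{lemma:corrected}
There is a power series $\Pi_1$ in $\nu$, defined in a conic neighborhood of $\{x\cdot x\ge0\}\setminus0$, such that $\cE_1\Pi_1=-2\cE_2(h,\Pi_0)$. The coefficient of $\nu^j$ in $\Pi_1$ is twisted of degree $n-2-j$.
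\end{lemma}

\begin{proof}
We solve the equation for each $q$ in \eqref{eq:h}, in the rest frame of $q$, and then integrate. Let $\mathcal O$ be the span of the functions $t^ar^{2i-\ell-1}Y_\ell$ on $r>0$, where $a,i\ge0$ and $Y_\ell$ is a spherical harmonic of degree $\ell$. These functions are twisted. The space $\mathcal O$ contains $1/r$, and it is preserved by derivatives and by multiplication by polynomials. So the source has components in $\mathcal O$. It is divergence-free by the second-order Bianchi identity, since both arguments of $\cE_2$ solve the linearized vacuum equations on $r>0$.

It therefore suffices to solve $\Box b=S$, $\dv b=0$ in $\mathcal O$ for a symmetric divergence-free $S$, by a linear operator that respects homogeneity. We have
\[
\Delta(r^{2i-\ell-1}Y_\ell)=2i(2i-2\ell-1)\,r^{2i-\ell-3}Y_\ell,
\]
and the coefficient is nonzero for $i\ge1$. So $\Delta$ has a right inverse on $\mathcal O$, and $\Box$ has the right inverse $\sum_j\pa_t^{2j}\Delta^{-j-1}$. On the kernel of $\Box$, the operator $\pa_t$ has the right inverse
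\[
\pa_t^{-1}Z=\int_0^tZ\,dt+\Delta^{-1}(\pa_tZ|_{t=0}).
\]
Now $Z=\dv\Box^{-1}S$ lies in that kernel. Subtract from $\Box^{-1}S$ the symmetric tensor $b'$ with $b'^{ij}=0$, $b'^{0i}=\pa_t^{-1}Z^i$ and $b'^{00}=\pa_t^{-1}(Z^0-\pa_ib'^{0i})$.
\end{proof}

Since $\cE$ is an Euler--Lagrange expression, its linearization at any metric is formally self-adjoint. Hence there are multilinear currents $J$ and $J'$, with constant coefficients and one derivative, such that
\begin{align*}
\dv J(b,\Pi)&=\Pi\cdot\cE_1b-b\cdot\cE_1\Pi,\\
\dv J'(h,a,\Pi)&=2\Pi\cdot\cE_2(h,a)-2a\cdot\cE_2(h,\Pi).
\end{align*}
We abbreviate $Q_u(J(b,\Pi_0))$ to $Q_u[b]$, and likewise for $Q_r$.

\begin{lemma}\label{lemma:tensor}
Let $\Psi$ have degree $-n-1$ and waveform $au^{-n}$. Suppose that $N_u\Psi=0$, and that $N_r\Psi$ and $\cE_1\Psi$ are regular near $\pa\cC$. Then $Q_r[\Psi]=2\pi a$.
\end{lemma}

\begin{proof}
Call $F$ \emph{mild} if $N_uF=0$ and $N_rF$ has no polar part. By Lemma~\ref{lemma:flux}(1), we may integrate by parts inside $\Res$ when one factor is mild and the other is a polynomial. Let $\varphi=(\Riem\Psi)_{0\ve0\ve}$ and $S=\Ric(\Psi\log r)$. Both $S$ and $\Riem(\Psi\log r)-\log r\Riem\Psi$ are mild. By \eqref{eq:boxriem},
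\[
\Box\Riem(\Psi\log r)_{0\ve0\ve}=\pa_t^2S_{\ve\ve}-2\pa_t\pa_\ve S_{0\ve}+\pa_\ve^2S_{00}.
\]
Also $\pa_t\chi=1$ and $\pa_\ve\chi=0$. Using Lemma~\ref{lemma:flux}(1) in the first and last steps, we get
\[
Q_r[\Psi]=\Res(\chi^{n-1}S_{\ve\ve})=\frac{\Res\big(\chi^{n+1}\Box(\varphi\log r)\big)}{n(n+1)}=\frac{Q_r(\varphi)}{n(n+1)}.
\]
Since $\rad\varphi=-\frac12n(n+1)a$ at $k$, Lemma~\ref{lemma:polar} gives the result.
\end{proof}

\subsection{The recursion}

In what follows, we take the coefficient of $\nu^{n-2}$ in every residue, charge and integral. This is the coefficient that has the required degree.

We begin with the third-order equation. The current
\[
\cJ(a,b)=J(b,\Pi_0)+J(a,\Pi_1)+J'(h,a,\Pi_0)
\]
satisfies, by Lemma~\ref{lemma:corrected},
\begin{equation}\label{eq:current}
\dv\cJ(a,b)=\Pi_0\cdot\big(\cE_1b+2\cE_2(h,a)\big)+\Pi_1\cdot\cE_1a .
\end{equation}
Near $\pa\cC$ the vacuum equations give
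\[
\dv\cJ(h_2,h_3)=-\Pi_0\cdot\cE_3(h,h,h)-\Pi_1\cdot\cE_2(h,h).
\]
This is regular, so its residue vanishes. By Lemma~\ref{lemma:flux}(1) and Proposition~\ref{prop:series}(2),
\[
Q_u\big(\cJ(D_uh,D_uh_2)\big)+Q_r\big(\cJ(D_rh,D_rh_2)\big)=0 .
\]
The field $\cJ(D_rh,0)$ is regular, so it does not contribute to $Q_r$. The field $\cJ(D_uh,0)$ is bilinear in twisted functions and has degree $-3$, so it is odd. By \eqref{eq:current}, its divergence outside the cone is $2\Pi_0\cdot\cE_2(h,D_uh)=-8\pi\Pi_0\cdot D_u\tau$. Lemma~\ref{lemma:flux}(3) now yields
\begin{equation}\label{eq:exterior}
Q_u[D_uh_2]+Q_r[D_rh_2]=8\pi\int^\times_{\mathcal D}\Pi_0\cdot D_u\tau .
\end{equation}

Next we use the second-order equation inside the cone. We must first subtract the logarithm from $D_uh_2$. For a vector $a$ let $Y_a=q\,(a\cdot\pa)-a\,(q\cdot\pa)$, a vector of operators with $\pa\cdot Y_a=0$. With $\odot$ the symmetrized tensor product, define $\Theta$ by
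\begin{equation}\label{eq:Theta}
\bar\Theta=4\int Y_{c(q)}\odot Y_{c(q)+2P}\ e^{-\nu c(q)\cdot\pa}\,\frac{\log u_q}{r_q}\,d\mu(q).
\end{equation}
It has the following properties.
\begin{itemize}
\item $N\Theta=N_u\Theta=DD_uh$ and $N_r\Theta=0$, because $q\cdot\pa$ kills $r_q$.
\item $\cE_1\Theta=8\pi\tau'$, where $\tau'$ is obtained from \eqref{eq:Theta} by replacing $4\log u_q/r_q$ with $\log(-q\cdot x)\,\dirac_q$. This follows from $\dv\bar\Theta=0$ and \eqref{eq:LW}. We extend $\tau'$ by zero outside $\cC$.
\item $\Theta$ has waveform $\mathsf R\tau'$. Indeed, the $r^{-1}$ coefficient of $F(u_q)/r_q$ and the integral of $\dirac(u+k\cdot x)F(-q\cdot x)\,\dirac_q$ both equal $F(u/|k\cdot q|)/|k\cdot q|$. On both, $\pa$ acts as $-k\,\pa_u$.
\item $Q_u[\Theta]=0$. To see this, replace $\log u_q$ in \eqref{eq:Theta} by $\frac12\log^2u_q$, and apply Lemma~\ref{lemma:flux}(1) to the resulting vacuum solution near $\pa\cC$.
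\end{itemize}
By Proposition~\ref{prop:series}(2), $D_uh_2-\Theta$ is homogeneous. So Lemma~\ref{lemma:flux}(2) gives
\begin{equation}\label{eq:interior}
Q_r[D_uh_2-\Theta]-Q_u[D_uh_2]=8\pi\int^\times_\cC\Pi_0\cdot(D_u\tau-\tau').
\end{equation}

Let $\Psi=Dh_2-\Theta$. Adding \eqref{eq:exterior} and \eqref{eq:interior}, we obtain
\begin{equation}\label{eq:sum}
Q_r[\Psi]=8\pi\int^\times_{\chi>0}\Pi_0\cdot(D_u\tau-\tau').
\end{equation}
We have $N_u\Psi=DD_uh-N_u\Theta=0$. Near $\pa\cC$, both $N_r\Psi=DD_rh$ and $\cE_1\Psi=8\pi D\tau$ are regular. Hence Lemma~\ref{lemma:tensor} applies to the coefficient of $\nu^{n-2}$ in $\Psi$. On the other hand, if $S$ is homogeneous of degree $-n-3$, polar coordinates give
\[
\mathsf RS=4u^{-n}\int^\times_{\chi>0}\Pi_0\cdot S .
\]
So \eqref{eq:sum}, for all $n\ge2$, says that $\Psi$ has waveform $\mathsf R(D_u\tau-\tau')$. Adding $\Theta$, we find that $Dh_2$ has waveform $\pa_\nu\mathsf R\tau$. Since $D_r$ acts on waveforms as $2(P\cdot k)\pa_u$, Proposition~\ref{prop:series}(3) and (4) give
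\[
\big(\pa_\nu+2(P\cdot k)\pa_u\big)\sum_{n\ge1}C_n\frac{\nu^{n-1}}{u^n}=\pa_\nu\sum_{n\ge1}B_n\frac{\nu^{n-1}}{u^n}.
\]
The coefficient of $(n-1)\nu^{n-2}u^{-n}$ in this identity is \eqref{eq:recursion}. The proof of Theorem~\ref{mainthm} is complete.\qed

\appendix

\section{Schwarzschild ends}\label{app:schw}

We check that a Schwarzschild end satisfies Definition~\ref{def:data}. Let $H=m/r$ and $k=(1,\mathbf x/r)$. In outgoing coordinates the Schwarzschild metric of mass $m$ is $\eta+2H\,du^2$. It has the coframe $e=dx-Hk\,du$, with connection
\[
\omega_{ab}=(k_b\pa_aH-k_a\pa_bH)\,du+H(k_a\,dk_b-k_b\,dk_a).
\]
The functions $H$, $\pa H$, $k$ and $u$ are smooth near $\scri$. Moreover $k\cdot x=-u$, $x\cdot dk=0$ and $x\cdot\pa H=-H$. So $\omega$, $\omega x$ and $\theta$ are smooth near $\scri$.

The Weyl tensor is $mr^{-3}$ times a smooth function of $k$. It is invariant under the linear isometries of the $(t,r)$-plane, and $I$ is one of them. Since $\sigma/r=e^s/|y|$, the tensor $\sW=\sigma^3W$ is also smooth. All these quantities are linear in $m$.

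Now take Cauchy data on $\{t=1\}$ that agree with those of this metric for $r\ge\frac14$, with $f$ supported in a fixed compact set. Suppose that $m$ is small and that the data are close to Minkowski data, in a high Sobolev norm, on $r\le1$. The solution is Schwarzschild for $u<\frac34$, and the part of $\Sigma$ with $u\ge\frac23$ is a compact subset of $\cC$. By Cauchy stability, the solution induces small admissible data on $\Sigma$.

\section{The high harmonics}\label{app:explicit}

All but finitely many harmonics of $C_n$ have a simpler form. Set
\[
\mathsf j(p)=(k\cdot c(p))(\ve\cdot p)-(k\cdot p)(\ve\cdot c(p)).
\]

\begin{proposition}
For $n\ge2$, the difference
\[
C_n-4(-1)^n\int\frac{\mathsf j(p)^2\,(k\cdot c(p))^{n-2}}{k\cdot p}\,d\mu(p)
\]
contains only spin-weighted harmonics with $2\le\ell\le n-1$. In particular it vanishes for $n=2$.
\end{proposition}

\begin{proof}
Define $\Theta_0$ by \eqref{eq:Theta} with $Y_c$ in place of $Y_{c+2P}$. Then $N_u(D_uh_2-\Theta_0)=0$. By Lemma~\ref{lemma:polar}, the coefficient of $\nu^{n-2}$ in $\rad\Riem(D_uh_2-\Theta_0)$ is a polynomial of degree $n+1$. It is a Weyl tensor annihilated by $k$, since $\dv\bar\Theta_0=0$. By Lemma~\ref{lemma:typeN} it is given by a polynomial of bidegree $(n-3,n+1)$, and such polynomials contain only the stated harmonics. Finally, the coefficients of $\nu^{n-2}$ in the waveforms of $D_uh_2$ and $\Theta_0$ are
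\[
\frac{(n-1)C_n}{u^n}\qquad\text{and}\qquad-4\int\frac{\mathsf j^2\,(k\cdot c)^{n-2}}{(n-2)!\ k\cdot p}\,d\mu\ \pa_u^n\log u .\qedhere
\]
\end{proof}

Formula \eqref{eq:C1} and the case $n=2$ are the continuum versions of the coefficients of \cite{SS2} for a single incoming body. For general $n$ the proposition gives the part of the tail that was found in \cite{Fontaine}.

\end{document}
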